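\documentclass[11pt]{amsart}

\usepackage[dvipsnames]{xcolor}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}
\definecolor{darkblue}{rgb}{0.0,0,0.7}
\hypersetup{colorlinks=true, citecolor=darkblue, linkcolor=darkblue}
\newcommand{\defn}[1]{\emph{\color{darkblue} #1}}
\setlist[enumerate]{label=\textnormal{({\roman*})},ref={\roman*}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\nn{\mathbb N}
\def\zz{\mathbb Z}
\def\rr{\mathbb R}
\def\cc{\mathbb C}
\def\ff{\mathbb F}
\def\la{\lambda}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\om{\omega}
\def\<{\langle}
\def\>{\rangle}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cR{\mathcal R}
\def\bE{\mathbf E}
\def\bL{\mathbf L}
\def\bc{\mathbf c}
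\def\bs{\mathbf s}
\def\fn{\mathfrak n}
\def\Sc{\mathfrak S}
\def\nin{\noindent}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\code}{\mathsf{code}}
\newcommand{\ComCla}[1]{\textup{\textsf{#1}}}
\newcommand{\poly}{\ComCla{P}}
\newcommand{\NP}{\ComCla{NP}}
\newcommand{\RP}{\ComCla{RP}}
\newcommand{\coRP}{\ComCla{coRP}}

\begin{document}

\title[Vanishing without saturation]{Vanishing of Clebsch--Gordan and Schubert coefficients without saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the vanishing of tensor product multiplicities of the classical groups can be decided in probabilistic polynomial time, with weights in binary and unbounded rank. In types $B$ and $C$, where saturation fails, the existence of a polynomial time algorithm was an open problem. We obtain the same result for Schubert coefficients with Lehmer codes in binary, and for membership in Brascamp--Lieb polytopes. All three follow from one algorithm, which tests generic matrices of exponential size for nonsingularity.
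\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{Clebsch--Gordan vanishing}\label{ss:intro-CG}
Let $G$ be a complex reductive group, and let $V_\la$ be its irreducible representation with highest weight~$\la$. Consider the multiplicities
\[
c(\la^1,\ldots,\la^r) \, := \, \dim\big(V_{\la^1}\otimes\cdots\otimes V_{\la^r}\big)^G.
\]
For $r=3$ these are the \defn{Clebsch--Gordan {\rm (CG)} coefficients}, up to dualizing one factor. The \defn{CG~vanishing problem} asks whether $c(\la^1,\ldots,\la^r)=0$. The rank of $G$ is part of the input, and the weights are written in binary.

For $G=\GL_n$ the problem is in~$\poly$. Indeed, De~Loera and McAllister \cite{DM06}, and Mulmuley, Narayanan and Sohoni \cite{MNS12}, used the saturation theorem of Knutson and Tao \cite{KT99} to turn it into a linear program. The question for the other classical groups goes back to \cite{DM06,MN07}. In type $D$, saturation was recently proved in \cite{OAI26}, so the same approach now settles the case $r=3$.

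In types $B$ and $C$ saturation is false \cite{Ela92,KM06}. It holds up to a factor of two \cite{BK10,Sam12,HS15}, and thus linear programming applies to suitably even weights. For arbitrary weights, the known polynomial time algorithms need bounded rank \cite{DM06}, or are conditional on a positivity conjecture \cite{MN07}. Pak and Robichaux list CG~vanishing as an open problem in \cite[\S4.2]{PR26}. We solve it in probabilistic polynomial time.

\begin{thm}\label{t:CG}
For the groups $\Sp_{2n}$, $\Spin_{2n+1}$ and $\Spin_{2n}$, the CG~vanishing problem is in~$\coRP$. That is, there is a probabilistic algorithm which decides whether $c(\la^1,\ldots,\la^r)=0$ in time polynomial in $n$, $r$ and the bit length of the weights. It is always correct when the multiplicity is zero, and is correct with probability at least $\frac12$ otherwise.
\end{thm}

\subsection{Schubert vanishing}\label{ss:intro-Schub}
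The \defn{Schubert coefficients} $c^w_{u,v}$ are given by the expansion $\Sc_u\Sc_v=\sum_w c^w_{u,v}\Sc_w$ of a product of Schubert polynomials. Recall the \defn{Lehmer code} of a permutation,
\[
\code(w)_i \, := \, \big|\{j>i \,:\, w(j)<w(i)\}\big|.
\]
Codes of length $n$ index the Schubert polynomials in $n$ variables, just as partitions with at most $n$ parts index the Schur polynomials. Kirillov \cite[Conj.~6.28]{Kir04} conjectured that Schubert coefficients are saturated under the scaling of codes. This could have opened the way to linear programming, but the conjecture fails in both directions \cite{PR26,PS26}.

Pak and Robichaux \cite{PR25} placed Schubert vanishing in $\coRP$ when the permutations are written out in full. This amounts to writing the codes in unary. For codes in binary, Pak and Slonim \cite{PS26} gave an algorithm which is polynomial when the length of the codes is bounded. Our second result removes both restrictions.

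\begin{thm}\label{t:Schub}
Let $u,v,w$ be permutations given by their Lehmer codes in~$\nn^n$, written in binary, where $n$ is part of the input. Then the problem of deciding whether $c^w_{u,v}=0$ is in~$\coRP$.
\end{thm}

\subsection{Brascamp--Lieb polytopes}\label{ss:intro-BL}
The same method applies outside of algebraic combinatorics. Let $B_j:\rr^n\to\rr^{n_j}$, $1\le j\le k$, be surjective linear maps. Their \defn{Brascamp--Lieb polytope} consists of all $p\in\rr_{\ge0}^k$ such that $\sum_j p_jn_j=n$ and
\begin{equation}\label{eq:BL}
\dim U \, \le \, \sum_{j=1}^k p_j\dim B_jU \qquad \text{for all subspaces } U\subseteq\rr^n.
\end{equation}
By \cite{BCCT08}, these are the exponents for which the Brascamp--Lieb inequality holds with a finite constant. Garg, Gurvits, Oliveira and Wigderson \cite{GGOW18} test membership in time polynomial in the common denominator of~$p$. As far as we know, a polynomial dependence on the bit length of $p$ was open, cf.~\cite{FSG23}.

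\begin{thm}\label{t:BL}
Let $B_1,\ldots,B_k$ and $p$ be rational and written in binary. Then the problem of deciding whether $p$ lies in the Brascamp--Lieb polytope is in~$\RP$.
\end{thm}

\subsection{Generic matrices of exponential size}\label{ss:intro-main}
Each of these problems asks whether some determinant vanishes identically. With binary input the matrix is too large to write down, but it is built from a few pieces which are repeated many times.

Let $(V,\om)$ be a symplectic vector space. A \defn{block of width $c$} is a triple $\cB=(W,\be,\phi)$, where $W$ is a vector space, $\be$ is an alternating form on~$W$, and $\phi=(\phi_1,\ldots,\phi_c):W\to V^c$ is a linear map. A symmetric $c\times c$ matrix $s$ defines an alternating form
\[
\be_s(w,w') \, := \, \be(w,w') \, + \, \sum_{i,j=1}^c s_{ij}\,\om(\phi_iw,\phi_jw').
\]
We call $\cB$ \defn{nonsingular} if $\be_s$ is nondegenerate for some complex symmetric~$s$. The direct sum of two blocks is $(W\oplus W',\be\oplus\be',\phi\oplus\phi')$, and its width is $c+c'$. Note that the matrix $s$ for a direct sum need not be block diagonal, so the summands interact. We write $\cB^m$ for the sum of $m$ copies of~$\cB$.

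\begin{thm}\label{t:main}
Let $\om$ and the blocks $\cB_1,\ldots,\cB_k$ be given by rational matrices, and let $m_1,\ldots,m_k\in\nn$ be written in binary. Then the problem of deciding whether $\cB_1^{m_1}\oplus\cdots\oplus\cB_k^{m_k}$ is nonsingular is in~$\RP$.
\end{thm}

The algorithm reads the $m_j$ one bit at a time. At each step it doubles the current block, and then reduces its width by a random specialization of~$s$. In the end, exponentially many copies of a block have been specialized \emph{in the same way}. The heart of the paper is Lemma~\ref{l:fold}, which shows that this does not make the form degenerate.

The scheme is modeled on capacity scaling for network flows \cite{EK72}. The dimension count in the proof follows ideas of Schofield \cite{Sch92} and Crawley-Boevey \cite{CB96} on general representations of quivers. The determinants themselves are known. For tensor invariants they are the Pfaffians used by Sam \cite{Sam12}, following \cite{DW00} in type~$A$, and for Schubert coefficients they come from the criterion in \cite{BK06,Pur06} used in \cite{PR25}.

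\subsection{Structure of the paper}
Section~\ref{s:back} sets up the notation and relates blocks to Lagrangian subspaces. We prove Theorem~\ref{t:main} in Section~\ref{s:fold}, and deduce the other three theorems in Section~\ref{s:app}. Section~\ref{s:finrem} has final remarks and an open problem.

\section{Background}\label{s:back}

\subsection{Basic notation}\label{ss:back-basic}
Vector spaces are finite dimensional, and complex unless stated otherwise. A point of a variety defined over a countable field $K\subset\cc$ is \emph{generic over $K$} if it lies in no proper subvariety defined over~$K$. We write $\td_K x$ for the transcendence degree of $K(x)$ over~$K$.

A problem is in $\RP$ if it has a probabilistic polynomial time algorithm which rejects all negative instances, and accepts each positive instance with probability at least~$\frac12$. The class $\coRP$ consists of the complements of such problems. Any positive constant can replace $\frac12$, by repetition. We use the \emph{Schwartz--Zippel lemma} \cite{Sch80}: a nonzero polynomial of degree $D$ vanishes at a uniformly random point of $X^m$ with probability at most $D/|X|$.

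Let $d:=\dim V\ge2$, and let $(E,\<\cdot,\cdot\>)$ be another symplectic space, of dimension~$2c$. Its Lagrangian subspaces form an irreducible variety $\LG(E)$ of dimension $\delta(c):=\binom{c+1}{2}$. Those containing a given isotropic subspace of dimension $\rho$ form an irreducible variety of dimension $\delta(c-\rho)$. Note that
\begin{equation}\label{eq:delta}
\delta(c)-\delta(c-\rho) \, = \, \rho c-\tbinom{\rho}{2}.
\end{equation}

The product of the two forms is a nondegenerate symmetric form $(\cdot,\cdot)$ on $V\otimes E$. For $z=\sum_i v_i\otimes x_i\in V\otimes E$ and $e\in E$, let
\[
z(e) \, := \, \sum_i\<x_i,e\>\,v_i, \qquad q(z) \, := \, \sum_{i,j}\<x_i,x_j\>\,v_i\otimes v_j \, \in \, {\textstyle\bigwedge^2}V.
\]
We also view $z$ as a linear map $\xi\mapsto\xi z$ from $V^*$ to~$E$, and denote its image by $\row(z)$. Then $z(e)=0$ if and only if $e\perp\row(z)$, and $q(z)=0$ if and only if $\row(z)$ is isotropic.

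\subsection{Blocks and Lagrangians}\label{ss:back-Lag}
Let $\cB=(W,\be,\phi)$ be a block of width~$c$. Call it \defn{faithful} if $\ker\be\cap\ker\phi=0$. Every summand of a nonsingular block is faithful, since $\ker\be\cap\ker\phi\subseteq\ker\be_s$ for all~$s$.

Take $E=\cc^c\oplus\cc^c$ with $\<(x,y),(x',y')\>=x^Ty'-y^Tx'$, so that $V\otimes E=V^c\oplus V^c$. The graphs $S_s:=\{(x,sx)\}$ of symmetric matrices form an open subset of $\LG(E)$. Extend $\om$ to $V^c$ by summing over the coordinates, and define
\[
L(\cB) \, := \, \big\{(\phi w,y)\in V^c\oplus V^c \, : \, w\in W \ \text{ and } \ \be(w,w')+\om(y,\phi w')=0 \ \text{ for all } w'\in W\big\}.
\]
This construction commutes with direct sums.

\begin{prop}\label{p:Lag}
Let $\cB$ be faithful. Then $L:=L(\cB)$ is an isotropic subspace of $V\otimes E$ of dimension~$dc$, and $\ker\be_s\cong L\cap(V\otimes S_s)$ for every symmetric~$s$.
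\end{prop}

\begin{proof}
For two elements $(\phi w,y)$ and $(\phi w',y')$ of~$L$, their product is
\[
\om(\phi w,y')-\om(y,\phi w') \, = \, \be(w',w)+\be(w,w') \, = \, 0.
\]
By faithfulness, the map $(w,y)\mapsto\be(w,\cdot)+\om(y,\phi\,\cdot)$ from $W\oplus V^c$ to $W^*$ is onto, and its kernel is mapped isomorphically onto~$L$. Thus $\dim L=dc$. Finally, $(w,s\phi w)$ lies in this kernel if and only if $w\in\ker\be_s$.
\end{proof}

For a subspace $U\subseteq V$, let
\[
L_U \, := \, L\cap(U\otimes E), \qquad f(U) \, := \, \dim L_U-c\dim U.
\]
The function $f$ is additive under direct sums of blocks, and satisfies
\begin{equation}\label{eq:f-basic}
|f(U)| \, \le \, dc, \qquad f(U^\perp) \, = \, f(U).
\end{equation}
The equality holds because $L=L^\perp$ and $(U\otimes E)^\perp=U^\perp\otimes E$, which gives $\dim L_{U^\perp}=dc-2c\dim U+\dim L_U$. Also, $U\otimes S_s$ has codimension $c\dim U$ in $U\otimes E$, so it meets $L_U$ in dimension at least $f(U)$. Therefore:
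\begin{equation}\label{eq:f-neg}
\cB \text{ is nonsingular} \quad \Longrightarrow \quad f(U)\le0 \ \text{ for all } U.
\end{equation}

\section{Folding}\label{s:fold}

\subsection{Preliminaries}\label{ss:fold-prelim}
The following lemma is a quantitative Bertini theorem. Its bound does not depend on the degree of the variety.

\begin{lemma}\label{l:Bertini}
Let $U\subseteq V$ have dimension $\rho\ge1$, and let $\kappa\ge0$ and $\tau\ge1$ be integers. Let $A\subseteq U\otimes E$ be a linear subspace such that
\[
\dim\xi A \, \ge \, \kappa+(\tau+1)\rho \qquad \text{for all nonzero } \xi\in U^*.
\]
Let $C\subseteq A$ be an irreducible closed subvariety of codimension at most~$\kappa$. Then the constructible set
\[
\big\{e\in E \, : \, \dim\{z\in C:z(e)=0\}>\dim C-\rho\big\}
\]
has codimension at least $\tau$ in~$E$.
\end{lemma}

\begin{proof}
Let $R\subseteq E$ be a subspace with $\dim R\le(\tau-1)\rho$. Call $z\in A$ \emph{deficient for $R$} if $\dim(R+\row z)<\dim R+\rho$, that is, if $\xi z\in R$ for some nonzero $\xi\in U^*$. For a fixed $\xi$, this is a linear condition on $A$ of codimension at least $\kappa+2\rho$. The line $\cc\xi$ depends on $\rho-1$ parameters. Hence the deficient points of $C$ form a set of dimension at most $\dim C-\rho$.

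Now consider
\[
Z \, := \, \big\{(e,z_1,\ldots,z_\tau)\in E\times C^\tau \, : \, z_1(e)=\ldots=z_\tau(e)=0\big\}.
\]
Partition $C^\tau$ according to the set of those $i$ for which $z_i$ is deficient for $\row z_1+\ldots+\row z_{i-1}$. A part with $j$ deficient indices has dimension at most $\tau\dim C-j\rho$. Over each of its points, $e$ satisfies at least $(\tau-j)\rho$ independent linear equations. Thus
\[
\dim Z \, \le \, \dim E+\tau(\dim C-\rho).
\]
Over each $e$ from the set in the lemma, the fiber of $Z$ has dimension at least $\tau(\dim C-\rho+1)$. The result follows.
\end{proof}

\subsection{The folding lemma}\label{ss:fold-lemma}
Let $\cA=(W,\be,\phi)$ be a block of width~$c$. For a symmetric $c\times c$ matrix $s$ and a $(c-1)\times c$ matrix~$g$, the \defn{fold} of $\cA$ is the block of width $c-1$ given by
\[
\cA[s,g] \, := \, (W,\be_s,g\phi), \qquad \text{where} \quad (g\phi)_i \, := \, \sum_j g_{ij}\phi_j\,.
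\]
The form of $\cA[s,g]$ at a symmetric matrix $\sigma$ is $\be_{s+g^T\sigma g}$. So folding restricts the matrix $s$ to an affine subspace.

\begin{lemma}[Folding lemma]\label{l:fold}
Let $N,b\ge1$. Let $\cA$ be a block of width $c>2db+3d^3$, and let $\cR$ be a block of width $c_0\le Nb$. If $\cA^N\oplus\cR$ is nonsingular, then there exist $s$ and $g$ such that $\cA[s,g]^N\oplus\cR$ is nonsingular.
\end{lemma}

\begin{proof}
Let $L\subset V\otimes E$ and $f$ be associated with~$\cA$, and let $L_0\subset V\otimes E_0$ and $f_0$ be associated with~$\cR$. Write
\[
\bE:=E^N\oplus E_0, \qquad \bL:=L^N\oplus L_0, \qquad \bc:=Nc+c_0, \qquad a:=db.
\]
By \eqref{eq:f-basic} we have $|f_0|\le Na$, and by \eqref{eq:f-neg} we have $Nf+f_0\le0$. Hence
\begin{equation}\label{eq:f-upper}
f(U) \, \le \, a \qquad \text{for all } U\subseteq V.
\end{equation}
Call a subspace $U$ \defn{heavy} if $f(U)\ge-a-d-d^2$. If $U$ is heavy, then so is~$U^\perp$.

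Let $K_0\subset\cc$ be a countable algebraically closed field over which $\om$, $L$ and $L_0$ are defined. Fix $e\in E$ generic over~$K_0$.

\medskip
\nin{\bf Claim 1.} Let $U$ be heavy, let $\Phi\in\bigwedge^2U$, and let $C$ be an irreducible component of $\{z\in L_U:q(z)=\Phi\}$. Then
\[
\dim\{z\in C \, : \, z(e)=0\} \, \le \, \dim C-\dim U.
\]

\smallskip
We stress that $U$ and $\Phi$ are arbitrary here, and may depend on~$e$. We can assume that $\rho:=\dim U\ge1$. Let $\xi\in U^*$ be nonzero, with kernel~$U'$. Using \eqref{eq:f-upper} and $d\ge2$, we have:
\begin{align*}
\dim\xi L_U \, &= \, \dim L_U-\dim L_{U'} \, = \, c+f(U)-f(U') \\
&\ge \, 3d^3-d-d^2 \, \ge \, \tbinom{\rho}{2}+(d^2+1)\rho.
\end{align*}
By Krull's theorem, $C$ has codimension at most $\binom\rho2$ in~$L_U$. By Lemma~\ref{l:Bertini}, the vectors violating the inequality for this $C$ form a set of codimension at least $d^2$ in~$E$. This set is defined over the algebraic closure of $K_0(U,\Phi)$, and
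\[
\td_{K_0}(U,\Phi) \, \le \, \rho(d-\rho)+\tbinom\rho2 \, < \, d^2.
\]
Therefore every point of this set has transcendence degree less than $\dim E$ over~$K_0$. So $e$ is not in the set, which proves Claim~1.

\medskip
\nin{\bf Claim 2.} If $U$ is heavy, then $L\cap(U\otimes E+V\otimes e)=L_U$.

\smallskip
Apply Claim~1 to $U^\perp$, to $\Phi=0$, and to a component $C$ containing the origin. It shows that the image of $C$ under $z\mapsto z(e)$ has dimension $\dim U^\perp$. So the linear map $z\mapsto z(e)$ from $L_{U^\perp}$ to $U^\perp$ is onto. Now let $\ell\in L$ be of the form $\ell'+v\otimes e$, where $\ell'\in U\otimes E$. For every $z\in L_{U^\perp}$ we have $0=(z,\ell)=\om(z(e),v)$. Hence $v\in U$, which proves Claim~2.

\medskip
Let $I\subset\bE$ be the isotropic subspace spanned by the $N$ copies of~$e$, one in each summand~$E$. Let $K$ be the algebraic closure of $K_0(e)$. Let $S$ be generic over $K$ among the Lagrangians of $\bE$ containing~$I$.

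\medskip
\nin{\bf Claim 3.} We have $\bL\cap(V\otimes S)=0$.

\smallskip
Suppose that this intersection has dimension $h>0$. Let $\ell=(\ell_1,\ldots,\ell_N,\ell_0)$ be an element of it which is generic over $K(S)$. Since $\row(\ell)$ and $I$ lie in~$S$, we have
\begin{equation}\label{eq:ell}
q(\ell_1)+\ldots+q(\ell_N)+q(\ell_0) \, = \, 0, \qquad \ell_1(e)=\ldots=\ell_N(e)=0.
\end{equation}
Let $U\subseteq V$ be the smallest subspace such that $\ell\in U\otimes\bE+V\otimes I$, and let $\rho:=\dim U$. Then $I+\row(\ell)$ has dimension $N+\rho$, so $\td_{K(\ell)}S\le\delta(\bc-N-\rho)$. On the other hand, $\td_K(S,\ell)=\delta(\bc-N)+h$. By \eqref{eq:delta}, we get:
\begin{equation}\label{eq:lower}
\td_K\ell \, \ge \, h+\rho(\bc-N)-\tbinom\rho2.
\end{equation}
For an upper bound, observe that $\ell$ lies in $\bL\cap(U\otimes\bE+V\otimes I)$. This linear space is defined over $K(U)$, and has dimension at most $N(\dim L_U+d-\rho)+\dim(L_0)_U$. Thus
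\[
\td_K\ell \, \le \, \rho(d-\rho)+N(\dim L_U+d-\rho)+\dim(L_0)_U\,.
\]
Comparing with \eqref{eq:lower} gives $N\big(f(U)+d\big)+f_0(U)\ge-d^2$. Since $f_0(U)\le Na$, the subspace $U$ is heavy. By Claim~2, we have $\ell_i\in L_U$ for all $1\le i\le N$. Hence $\ell\in U\otimes\bE$, the rank of $\ell$ is exactly~$\rho$, and $\rho\ge1$.

We now deform $\ell$ so as to remove the conditions $\ell_i(e)=0$. Let $\Phi_i:=q(\ell_i)$, and let $K'$ be the algebraic closure of $K(U,\ell_0,\Phi_1,\ldots,\Phi_N)$. Let $C_i$ be an irreducible component of $\{z\in L_U:q(z)=\Phi_i\}$ which contains~$\ell_i$. By Claim~1 and~\eqref{eq:ell},
\[
\td_{K'}\ell \, \le \, \sum_{i=1}^N(\dim C_i-\rho).
\]
Let $\tilde\ell\in\bL$ be a point of $C_1\times\cdots\times C_N\times\{\ell_0\}$ which is generic over~$K'$. Then $q(\tilde\ell)=0$. Moreover, $\tilde\ell$ lies in $U\otimes\bE$ and specializes to~$\ell$, so its rank is~$\rho$. Thus $\tilde\ell$ determines $U$, as well as $\ell_0$ and all~$\Phi_i$. This means that $K'$ is algebraic over a subfield of $K(\tilde\ell)$. Using \eqref{eq:lower}, we conclude:
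\begin{align*}
\td_K\tilde\ell \, &= \, \td_KK'+\sum_{i=1}^N\dim C_i \, \ge \, \td_K\ell+N\rho \\
&\ge \, h+\delta(\bc)-\delta(\bc-\rho).
\end{align*}

Let $Y\subseteq\bL$ be the set of points of rank $\rho$ in the $K$-Zariski closure of~$\tilde\ell$. It is irreducible of dimension $\td_K\tilde\ell$, it contains~$\ell$, and $q$ vanishes on it. Consider
\[
Z \, := \, \big\{(z,T)\in Y\times\LG(\bE) \, : \, \row(z)\subseteq T\big\}.
\]
This is a bundle over $Y$ with irreducible fibers of dimension $\delta(\bc-\rho)$. So $Z$ is irreducible, and $\dim Z\ge h+\delta(\bc)$. The fiber of $Z\to\LG(\bE)$ over $S$ contains~$\ell$ and lies in $\bL\cap(V\otimes S)$, so it is nonempty of dimension at most~$h$. By the theorem on dimensions of fibers, the map $Z\to\LG(\bE)$ is dominant. Thus $\bL\cap(V\otimes T)\ne0$ for all $T$ in a dense subset of $\LG(\bE)$, and hence for all~$T$. By Proposition~\ref{p:Lag}, this contradicts the nonsingularity of $\cA^N\oplus\cR$, and proves Claim~3.

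\medskip
To finish the proof, write $e=(x,y)$, where $x\ne0$. Choose a symmetric $s$ with $sx=y$, and a matrix $g$ with kernel~$\cc x$. The graph of $\bs_0:=s\oplus\cdots\oplus s\oplus0$ contains~$I$. Being a graph is an open condition, so the generic Lagrangian $S\supseteq I$ is also the graph of a symmetric matrix~$\bs$. The difference $\bs-\bs_0$ annihilates the $N$ copies of~$x$. Therefore $\bs=\bs_0+\mathbf g^T\sigma\mathbf g$ for some symmetric~$\sigma$, where $\mathbf g:=g\oplus\cdots\oplus g\oplus1$. The form of $\cA[s,g]^N\oplus\cR$ at $\sigma$ equals the form of $\cA^N\oplus\cR$ at~$\bs$. It is nondegenerate by Claim~3 and Proposition~\ref{p:Lag}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:fold-proof}
After rescaling the bases, we can assume that all input matrices are integral. Let $\cB:=\cB_1^{m_1}\oplus\cdots\oplus\cB_k^{m_k}$. Let $b\ge1$ be an upper bound on the sum of the widths of $\cB_1,\ldots,\cB_k$, let $t:=2db+3d^3$, and suppose that all $m_j<2^M$. Consider the following procedure.

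\smallskip
\begin{enumerate}
\item Let $\cA$ be the zero block, of width zero.
\item For $i=M-1,\ldots,1,0$, do the following. Replace $\cA$ by the direct sum of $\cA\oplus\cA$ and of those $\cB_j$ for which the binary digit of $m_j$ at $2^i$ is one. Then, while the width of $\cA$ exceeds~$t$, replace $\cA$ by $\cA[s,g]$, with new matrices $s$ and $g$ each time.
\item Let $\Delta$ be the determinant of the form of $\cA$ at a new symmetric matrix~$\sigma$.
\end{enumerate}
\smallskip

\nin
The width never exceeds $2t+b$, and there are at most $M(t+b)$ folds. We regard $\Delta$ as a polynomial with integer coefficients in the entries of all the matrices $s$, $g$ and~$\sigma$. There are polynomially many such variables.

\medskip
\nin{\bf Claim.} The block $\cB$ is nonsingular if and only if $\Delta\not\equiv0$.

\smallskip
Every value of $\Delta$ is the determinant of the form of $\cB$ at some symmetric matrix. This gives one direction. For the other, let $\cR_i:=\bigoplus_j\cB_j^{\,m_j\bmod2^i}$, which has width at most $2^ib$. We show that the matrices can be chosen so that $\cA^{2^i}\oplus\cR_i$ is nonsingular at the end of round~$i$. At the start this holds with $i=M$, since $\cR_M=\cB$. The doubling in round $i$ only regroups $\cA^{2^{i+1}}\oplus\cR_{i+1}$ as $\cA^{2^i}\oplus\cR_i$, with the new~$\cA$. Each fold preserves nonsingularity for a suitable choice of $s$ and~$g$, by Lemma~\ref{l:fold} with $N=2^i$. Since $\cR_0$ is the zero block, the final $\cA$ is nonsingular. This proves the claim.

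\medskip
It remains to test whether $\Delta\equiv0$. Below, $P$ stands for a polynomial in the size of the input. The matrix in step~(iii) has order at most~$2^P$. Its entries have degree at most $2M(t+b)+1$, and the absolute values of their coefficients add up to at most~$2^P$. Thus $\Delta$ has degree at most $2^P$ and coefficients of absolute value at most $2^{2^P}$, for a larger~$P$. In particular, a nonzero coefficient has at most $2^P$ prime divisors. Choose a random prime $p$ with a sufficiently large polynomial number of bits, and random values of the variables in~$\ff_p$. If $\Delta\not\equiv0$, then its value is nonzero with probability at least~$\frac34$, by the Schwartz--Zippel lemma. If the search for a prime fails within the allotted time, we reject.

To decide if the value is zero, run the procedure over $\ff_p$ and \emph{trim} the block $\cA=(W,\be,\phi)$ after each round, as follows. If $\be(w,w')\ne0$ for some $w,w'\in\ker\phi$, replace $W$ by the $\be$-orthogonal complement of $\<w,w'\>$. This splits off a nonsingular summand of width zero. Such a summand is not affected by later steps, so it does not change the answer. Repeat until $\be$ vanishes on $\ker\phi$.

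If now $\ker\be\cap\ker\phi\ne0$, then the final form is degenerate, and we reject. Otherwise $\be$ embeds $\ker\phi$ into $(W/\ker\phi)^*$, and thus $\dim W\le2dt$. So all computations are linear algebra over $\ff_p$ in polynomial dimension. We accept if the final form is nondegenerate, which can happen only when $\Delta\not\equiv0$. \qed

\section{Applications}\label{s:app}

\subsection{Invariants and Pfaffians}\label{ss:app-Pf}
Let $V_0$ be a vector space with a nondegenerate form $\theta$ which is alternating or symmetric. Let $H$ be the group $\Sp(V_0)$ or $\Or(V_0)$, respectively. A \defn{column} is a triple $(W,\be,\phi)$, where $\be$ is an alternating form on $W$ and $\phi:W\to V_0$ is linear. Contract a generator of the top exterior power of $W$ with $\exp(\be)\in\bigwedge W^*$, and apply~$\phi$. This gives an element $\eta\in\bigwedge V_0$, defined up to a scalar, which we call the \emph{multivector} of the column. For example, a subspace $F\subseteq V_0$ is a column with $\be=0$, and its multivector spans $\bigwedge^{\dim F}F$.

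The next lemma is a form of the skew first fundamental theorem \cite{Howe95}, cf.~\cite{Sam12}.

\begin{lemma}\label{l:Pf}
Let $(W_i,\be_i,\phi_i)$, $1\le i\le m$, be columns with multivectors~$\eta_i$. The following are equivalent.
\begin{enumerate}
\item Some $H$-invariant linear form on $(\bigwedge V_0)^{\otimes m}$ is nonzero at $\eta_1\otimes\cdots\otimes\eta_m$.
\item The alternating form
\begin{equation}\label{eq:Pf}
\sum_i\be_i(w_i,w'_i) \, + \, \sum_{i,j}s_{ij}\,\theta(\phi_iw_i,\phi_jw'_j)
\end{equation}
on $W_1\oplus\cdots\oplus W_m$ is nondegenerate for some matrix~$s$, where $s$ is symmetric for $H=\Sp(V_0)$ and skew-symmetric for $H=\Or(V_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $(\bigwedge V_0)^{\otimes m}$ with $\bigwedge(V_0^m)$. For $s$ as in (ii), consider the $2$-form $\Omega_s(v,v'):=\sum_{i,j}s_{ij}\theta(v_i,v'_j)$ on~$V_0^m$. By the first fundamental theorem \cite[\S5.3]{GW09}, the $H$-invariant multilinear forms on $V_0$ are spanned by products of pairings~$\theta$. Antisymmetrizing, we see that the $H$-invariants in $\bigwedge(V_0^m)^*$ are generated by the forms~$\Omega_s$. These forms commute. So in degree $2l$ the invariants are spanned by the powers $\Omega_s^l$, and in total they are spanned by the elements $\exp(\Omega_s)$. Finally, the value of $\exp(\Omega_s)$ at $\eta_1\wedge\cdots\wedge\eta_m$ is the Pfaffian of \eqref{eq:Pf}, up to a nonzero scalar.
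\end{proof}

\subsection{Proof of Theorem~\ref{t:CG}}\label{ss:app-CG}
Let $V_0$ be the defining representation of $\Sp_{2n}$, $\SO_{2n+1}$ or $\SO_{2n}$. Let $e_i,f_i\in V_0$ be weight vectors of weights $\pm\varepsilon_i$, with $\theta(e_i,f_i)=1$. Weights of $G$ are vectors in~$\zz^n$, or in $(\zz+\frac12)^n$ for the spin groups.

If the number of half-integral weights among the $\la^i$ is odd, then a central element acts on the tensor product by $-1$, and the multiplicity is zero. Otherwise, after adding a zero weight if necessary, we can split the weights into pairs $(\la,\mu)$, such that $\la$ and $\mu$ are both integral or both half-integral.

We first describe $V_\la\otimes V_\mu$ for one such pair. For a weight $\ga$ and an integer $p\ge1$, let
\[
F_p(\ga) \, := \, \<e_i:\ga_i\ge p\> \, \oplus \, \<f_i:\ga_i\le-p\>.
\]
These are nested isotropic subspaces. There are at most $n$ distinct nonzero ones, and the number of times each occurs is easily computed in binary. Let $x(\ga)$ be the tensor product of the multivectors of all nonzero $F_p(\ga)$. If $\ga$ is half-integral, include one more factor, the vector $\psi_\epsilon$ of weight $\epsilon=\frac12\,\mathrm{sign}(\ga)$ in the spin module~$\Sigma$. In type $D$, this module is the sum of the two half-spin representations.

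All factors of $x(\la)$ are highest weight vectors, so $x(\la)$ is a highest weight vector generating~$V_\la$. Similarly, $x(w_\circ\mu)$ is a lowest weight vector generating~$V_\mu$, where $w_\circ$ is the longest element of the Weyl group. Pairs of opposite Borel subgroups form a dense $G$-orbit in $G/B\times G/B$. Hence
\[
x_{\la\mu} \, := \, x(\la)\otimes x(w_\circ\mu)
\]
generates $V_\la\otimes V_\mu$ as a $G$-module.

For a half-integral pair, we replace the two spinors $\psi_\epsilon\otimes\psi_{\epsilon'}$ by one more column. Let $\mathrm{Cl}$ be the Clifford algebra with relations $vv'+v'v=2\theta(v,v')$. We identify it with $\bigwedge V_0$ by antisymmetrization. The $G$-module $\Sigma\otimes\Sigma\cong\End\Sigma$ is isomorphic to $\mathrm{Cl}$ in type~$D$, and to its even part in type~$B$, see \cite[Ch.~6]{GW09}. Up to a scalar, $\psi_\epsilon\otimes\psi_{\epsilon'}$ is the operator which sends $\psi_{-\epsilon'}$ to $\psi_\epsilon$ and kills the other weight vectors. This operator is proportional to $\chi_1\cdots\chi_n$, where
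\[
\chi_i \, := \, e_if_i,\ \ f_ie_i,\ \ e_i,\ \ f_i
\]
when the signs of $(\epsilon_i,\epsilon'_i)$ are $(+,-)$, $(-,+)$, $(+,+)$, $(-,-)$, respectively. In type $B$ only the first case occurs. Note that $e_if_i=e_i\wedge f_i+1$ and $f_ie_i=-(e_i\wedge f_i-1)$, and that distinct $\chi_i$ involve orthogonal subspaces. Thus $\chi_1\cdots\chi_n$ is the multivector of the following column. The space $W\subseteq V_0$ is spanned by the vectors which occur in the~$\chi_i$, and the map $\phi$ is the inclusion. The form is given by $\be(e_i,f_i)=2\epsilon_i$ when $\epsilon'_i=-\epsilon_i$, and is zero on the other pairs of basis vectors.

In summary, $x_{\la\mu}$ is a tensor product of multivectors of columns. So is $g\,x_{\la\mu}$ for $g\in G$, with each $\phi$ replaced by~$g\phi$. The whole product $V_{\la^1}\otimes\cdots\otimes V_{\la^r}$ is now a submodule of some $(\bigwedge V_0)^{\otimes m}$. It is spanned by the vectors
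\[
X(\mathbf g) \, := \, \bigotimes_{(\la,\mu)} g_{\la\mu}\,x_{\la\mu},
\]
with an independent $g_{\la\mu}\in G$ for each pair. By complete reducibility, $c(\la^1,\ldots,\la^r)>0$ if and only if some $G$-invariant linear form is nonzero at some $X(\mathbf g)$.

For $G=\Sp_{2n}$ this is condition (i) in Lemma~\ref{l:Pf}. The form \eqref{eq:Pf} is then the form of a direct sum of blocks of width one, with $V=V_0$.

For the spin groups, $G$ acts through $\SO(V_0)$. An $\SO(V_0)$-invariant form is the sum of an $\Or(V_0)$-invariant form and a form which transforms by the determinant. Forms of the second kind become $\Or(V_0)$-invariant after we append the column $F=V_0$. So we apply Lemma~\ref{l:Pf} twice, with and without this column, and the multiplicity is positive if and only if one of the two tests succeeds.

We also need to pass from skew-symmetric to symmetric matrices. Let $V:=V_0\otimes\cc^2$, with the symplectic form $\om:=\theta\otimes\det$. Divide the columns into classes: the subspaces $gF_p(\ga)$ for one tensor factor form a class, and every other column is a class by itself. Number the classes, and let $\nu(i)$ be the class of column~$i$. Replace $\phi_i$ by $w\mapsto\phi_iw\otimes(1,\nu(i))$. For a symmetric matrix~$s$, the form of the resulting block is \eqref{eq:Pf} with the skew-symmetric matrix $\big(s_{ij}(\nu(j)-\nu(i))\big)$. All skew-symmetric matrices which vanish within each class arise in this way. The entries within a class do not affect \eqref{eq:Pf}, because the $gF_p(\ga)$ are nested and isotropic.

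Thus in all types the question is whether, for some $\mathbf g$, one of at most two direct sums of blocks is nonsingular. Each sum has $O(nr)$ distinct summands, with multiplicities given in binary.

It remains to choose~$\mathbf g$. Let each $g_{\la\mu}$ be the product $\prod_\al\exp(z_\al E_\al)$ over all roots, with the negative roots first. The maximal torus acts on $x_{\la\mu}$ by scalars, and the big cell is dense, so nothing is lost. The determinant of \eqref{eq:Pf} is then a polynomial in $s$ and~$z$, of at most exponential degree. Choose the $z_\al$ to be random integers with polynomially many bits. If this polynomial is nonzero, then it stays nonzero as a polynomial in~$s$ with probability at least~$\frac34$. Now apply Theorem~\ref{t:main}. \qed

\begin{ex}\label{ex:Sp}
Let $G=\Sp_{2n}$, and let all three weights be $(k,\ldots,k)$. There are $k$ copies of each of three generic Lagrangian subspaces. In a suitable basis $V_0=\cc^n\otimes\cc^2$, and these subspaces are $\cc^n\otimes u_i$ for three pairwise independent vectors~$u_i$. So \eqref{eq:Pf} is a direct sum of $n$ copies of a generic skew-symmetric $3k\times3k$ matrix whose three diagonal $k\times k$ blocks are zero. This matrix is nonsingular if and only if $k$ is even. When $n$ is even, the sum of the weights is always in the root lattice, and we recover the failure of saturation. The algorithm detects this obstruction in time polynomial in $n$ and $\log k$.
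\end{ex}

\subsection{Proof of Theorem~\ref{t:Schub}}\label{ss:app-Schub}
Let $N\ge1$ be an upper bound on the entries of the three codes, and let $M:=n+N$. Then $u,v,w\in S_M$, and they increase on the positions after~$n$. Their first $n$ values are computed from the codes in polynomial time.

Let $P\subset\GL_M$ be the upper triangular parabolic subgroup with blocks of sizes $1,\ldots,1,N$, and let $\fn_P$ be its nilradical. Set $u_1:=u$ and $u_2:=v$. Let $u_3$ be the permutation with $u_3(i)=M+1-w(i)$ for $i\le n$, which increases afterwards. By Poincar\'e duality, $c^w_{u,v}$ is the intersection number on $\GL_M/P$ of the Schubert classes of $u_1,u_2,u_3$. Let
\[
R_k \, := \, \big\<E_{ij} \, : \, i<j,\ u_k(i)>u_k(j)\big\> \, \subseteq \, \fn_P\,.
\]
We use the following criterion, see \cite[Prop.~2]{BK06} and \cite{Pur06}: we have $c^w_{u,v}>0$ if and only if the sum map
\begin{equation}\label{eq:sum}
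p_1R_1p_1^{-1}\oplus p_2R_2p_2^{-1}\oplus p_3R_3p_3^{-1} \, \longrightarrow \, \fn_P
\end{equation}
is an isomorphism for some, equivalently for generic, $p_1,p_2,p_3\in P$.

Write the elements of $\fn_P$ as pairs $(\al,\zeta)$. Here $\al$ is in the space $\fn$ of strictly upper triangular $n\times n$ matrices, and $\zeta$ is an $n\times N$ matrix. Then $R_k$ consists of the pairs where $\al$ lies in $\mathfrak a_k:=R_k\cap\fn$, and the $j$-th column of $\zeta$ lies in
\[
D_{kj} \, := \, \big\<e_i \, : \, i\le n,\ u_k(i)>u_k(n+j)\big\> \, \subseteq \, \cc^n.
\]
For each $k$, at most $n+1$ of these subspaces are distinct. Their multiplicities are the sizes of the gaps which $u_k(1),\ldots,u_k(n)$ leave in $\{1,\ldots,M\}$.

Conjugation by $p=\left(\begin{smallmatrix}b&x\\0&g\end{smallmatrix}\right)$ sends $(\al,\zeta)$ to $(b\al b^{-1},\,b\al b^{-1}z+b\zeta y)$, where $y=g^{-1}$ and $z=-xg^{-1}$. For generic $p$, the matrices $b$, $y$ and $z$ are generic and independent. The diagonal torus preserves~$R_k$, so we can take $b$ unitriangular. Thus \eqref{eq:sum} becomes the map
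\begin{equation}\label{eq:sum2}
(\al_k,\zeta_k)_{k=1,2,3} \, \longmapsto \, \Big(\sum_k\al_k\,,\ \sum_k\al_kz_k+\sum_k\zeta_ky_k\Big),
\end{equation}
where $\al_k\in b_k\mathfrak a_kb_k^{-1}$, and the $j$-th column of $\zeta_k$ lies in $b_kD_{kj}$.

Let $V:=\cc^n\oplus(\cc^n)^*$, with the standard symplectic form. Take the direct sum of the following blocks.
\begin{enumerate}
\item One block of width $3n$, with $W=\fn^*\oplus\bigoplus_kb_k\mathfrak a_kb_k^{-1}$. The form $\be$ pairs $\fn^*$ with $\al_1+\al_2+\al_3$, and $\phi$ lists the $3n$ columns of $\al_1,\al_2,\al_3$ as vectors in $\cc^n\subset V$.
\item For all $k$ and $j$, the subspace $b_kD_{kj}\subseteq\cc^n\subset V$, as a block of width one with $\be=0$.
\item $N$ copies of the subspace $(\cc^n)^*\subset V$, as blocks of width one with $\be=0$.
\end{enumerate}
The underlying space of this sum is the direct sum of the domain of \eqref{eq:sum2} and of $\fn_P^*=\fn^*\oplus\big((\cc^n)^*\big)^N$. The form $\be_s$ vanishes on each of these two spaces. It pairs them via the map \eqref{eq:sum2}, with the entries of $y_k$ and $z_k$ given by distinct entries of~$s$. Hence $c^w_{u,v}>0$ if and only if the sum is nonsingular for some $b_1,b_2,b_3$.

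There are $O(n)$ distinct summands. As in \S\ref{ss:app-CG}, choose the $b_k$ with random integer entries of polynomial bit length, and apply Theorem~\ref{t:main}. \qed

\subsection{Proof of Theorem~\ref{t:BL}}\label{ss:app-BL}
Write $p_j=m_j/m_0$, and check that $p\ge0$ and $\sum_jm_jn_j=m_0n$. Let $D:=m_0n$. The function $m_0\dim U-\sum_jm_j\dim B_jU$ on complex subspaces is supermodular. So it has a unique largest maximizer, which is then real. Thus it suffices to test \eqref{eq:BL} over~$\cc$.

As in \cite{GGOW18}, consider the linear space $\mathcal M$ of $D\times D$ matrices
\[
\big(B_j\otimes Y_j\big)_{j} \, : \ \cc^n\otimes\cc^{m_0} \, \longrightarrow \, \bigoplus_j\cc^{n_j}\otimes\cc^{m_j},
\]
where $Y_j$ ranges over all $m_j\times m_0$ matrices. For a subspace $T$ of the domain, let $U$ be the smallest subspace with $T\subseteq U\otimes\cc^{m_0}$. Then the span $\mathcal MT$ of the images of $T$ is $\bigoplus_jB_jU\otimes\cc^{m_j}$. So \eqref{eq:BL} says precisely that $\dim\mathcal MT\ge\dim T$ for all~$T$.

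For any space $\mathcal M$ of $D\times D$ matrices, the last condition holds if and only if $\mathcal M\otimes\mathrm{Mat}_D(\cc)$ contains an invertible matrix. This is the degree bound of Derksen and Makam \cite{DM17}, combined with the description of the null cone in \cite{BD06}. In our case, $\mathcal M\otimes\mathrm{Mat}_D(\cc)$ is the same space with all $m_j$ replaced by~$Dm_j$, including~$m_0$.

Now let $V:=\cc^n\oplus(\cc^n)^*$. Take $Dm_0$ copies of the subspace~$\cc^n$, and $Dm_j$ copies of the row space of $B_j$ in $(\cc^n)^*$, as blocks of width one with $\be=0$. Their direct sum is nonsingular if and only if \eqref{eq:BL} holds. The multiplicities have polynomial bit length, so Theorem~\ref{t:main} applies. \qed

\section{Final remarks}\label{s:finrem}

\subsection{}
Our algorithms are probabilistic, and we do not prove that any of these problems is in~$\poly$. This would follow from the standard hardness assumption in \cite{IW97}, which implies $\RP=\poly$. Randomness enters in three places: the choice of flags, the choice of folds, and the choice of the prime, which keeps the numbers short.

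\begin{question}
Is CG~vanishing in types $B$ and $C$ in~$\poly$, unconditionally?
\end{question}

\subsection{}
For $r=3$, the exceptional groups are covered by the algorithm for bounded rank in \cite{DM06}, and type $A$ by the saturation theorem. So Theorem~\ref{t:CG} shows that the vanishing of CG~coefficients is in $\coRP$ for all complex simple Lie algebras.

\subsection{}
In \cite[\S4.2]{PR26}, the failure of saturation is compared with the hardness of vanishing. For Kronecker coefficients saturation fails and positivity is $\NP$-hard \cite{IMW17}. For CG and Schubert coefficients saturation also fails, but by Theorems~\ref{t:CG} and~\ref{t:Schub} their positivity is not $\NP$-hard unless $\NP=\RP$, even with binary input. Our proofs use neither a polytope nor a combinatorial interpretation. They need only that positivity is witnessed by a determinant in which the large parameters occur as multiplicities of blocks.

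\end{document}
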